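\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\Hau}{\mathcal H^1}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
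\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A characterization of rigid circle domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A circle domain is conformally rigid if its only conformal maps onto circle domains are M\"obius transformations. We give a necessary and sufficient condition for rigidity. In a quadrilateral, consider the two conjugate families of arcs that meet only countably many complementary components of the domain. We show that the product of their transboundary moduli is at most $1$, and that the domain is rigid exactly when this product equals $1$ for every quadrilateral. An equivalent condition is that functions of finite transboundary energy have no singular part on almost every line. It follows that rigidity is a local property.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

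A \textit{circle domain} is a domain in the Riemann sphere $\Chat$ whose complementary components are closed round disks and points. Koebe \cite{K1} conjectured that every domain can be mapped conformally onto a circle domain, and he proved this for finitely connected domains \cite{K2}. He and Schramm \cite{HS1} settled the countably connected case, and a proof of the full conjecture was recently announced by OpenAI \cite{OA1}. In the countably connected case the map is unique up to a M\"obius transformation, but in general it is not. The purpose of this paper is to determine when it is.

\begin{definition}
A circle domain $\Omega$ is \textit{conformally rigid} if each conformal map of $\Omega$ onto a circle domain agrees with a M\"obius transformation. A compact set is \textit{conformally removable} if each homeomorphism of $\Chat$ that is conformal off the set is a M\"obius transformation.
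\end{definition}

He and Schramm \cite{HS2} proved rigidity when $\partial\Omega$ has $\sigma$-finite length, and they proposed the following description of rigid domains.

\begin{conjecture}[Rigidity conjecture \cite{HS2}]\label{conj}
A circle domain is rigid if and only if its boundary is removable, and also if and only if every Cantor set in its boundary is removable.
\end{conjecture}

Ntalampekos and Younsi \cite{NY} proved rigidity when the quasihyperbolic distance is square integrable. Ntalampekos \cite{N1} then proved it when all compact sets of point components are countably negligible for extremal distance (CNED). OpenAI \cite{OA2} has announced that a removable boundary implies rigidity. Building on that work, Ntalampekos \cite[Theorem 1.10]{N2} obtained the strongest sufficient condition known to us: it is enough that all compact sets of point components be removable. None of these conditions is necessary. Indeed, Rajala \cite{R2} disproved Conjecture \ref{conj} by constructing a rigid circle domain whose point components form a non-removable Cantor set. See \cite{NY2} for a survey.

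Rajala's example shows that a characterization has to take into account how the disks are placed among the points. We do this with Schramm's transboundary modulus \cite{S}. Let $\Omega$ be any domain with $\infty\in\Omega$. Collapsing each complementary component to a point gives a space $X=\Omega\cup K$. The points $e\in K$ are the \textit{ends} of $\Omega$, and $B_e\subset\C$ denotes the component corresponding to $e$. A \textit{metric} is a pair $\vr=(\rho,w)$, where $\rho\geq0$ is a Borel function on $\Omega$, $w\geq 0$ is a function on $K$, and
\[
\|\vr\|^2\coloneqq\int_\Omega\rho^2+\sum_{e\in K}w(e)^2<\infty .
\]
The \textit{length} of a Borel set $A\subset X$ is
\[
\ell_\vr(A)\coloneqq\int_{A\cap\Omega}\rho\,d\Hau+\sum_{e\in A\cap K}w(e).
\]
For a family $\Gamma$ of arcs in $X$, the \textit{transboundary modulus} $\Mod\Gamma$ is the infimum of $\|\vr\|^2$ over all metrics with $\ell_\vr(\gamma)\geq1$ for every $\gamma\in\Gamma$.

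A \textit{quadrilateral} is a closed Jordan region $Q\subset X\setminus\{\infty\}$ whose boundary lies in $\Omega$, is piecewise smooth without cusps, and is divided into four consecutive sides $E,E',F,F'$. Let $m(Q)$ be the transboundary modulus of the arcs in $Q$ that join $E$ to $F$ and \textit{contain at most countably many ends}. Define $m'(Q)$ in the same way, using $E'$ and $F'$.

Finally, for a bounded continuous function $u\colon\Omega\to\R$, let $o_u(e)$ be the length of its interval of cluster values at $e$, and put $\vr_u\coloneqq(|\nabla u|,o_u)$. We write $u\in\T(\Omega)$ if $u\in W^{1,2}_{\rm loc}(\Omega)$ and the \textit{transboundary energy} $\|\vr_u\|^2$ is finite. Our main result is the following.

\begin{theorem}\label{main}
For a circle domain $\Omega$ with $\infty\in\Omega$, the following are equivalent.
\begin{enumerate}[\upshape(i)]
\item $\Omega$ is conformally rigid.
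\item $m(Q)\,m'(Q)=1$ for every quadrilateral $Q$.
\item $\inf_Q m(Q)\,m'(Q)>0$.
\item For each $u\in\T(\Omega)$ and each direction, almost every line $L$ in that direction satisfies
\begin{equation}\label{AC}
|u(x)-u(y)|\leq\int_{[x,y]\cap\Omega}|\nabla u|\,ds+\sum_{B_e\cap[x,y]\neq\emptyset}o_u(e)\qquad(x,y\in L\cap\Omega).
\end{equation}
\end{enumerate}
\end{theorem}

No assumption is made on the boundary, so the theorem covers all the rigid domains mentioned above, including Rajala's. Condition (ii) is a transboundary relative of the Ahlfors--Beurling criterion for negligible sets \cite{AB}, of the CNED condition, and of the reciprocity condition of \cite{R1}. It is conformally invariant, and therefore it settles the uniqueness question in Koebe's problem for arbitrary domains.

\begin{corollary}\label{cor:unique}
Let $\Omega$ be any domain with $\infty\in\Omega$. Then $m(Q)\,m'(Q)\leq1$ for every quadrilateral $Q$. Equality holds for all $Q$ if and only if the conformal map of $\Omega$ onto a circle domain is unique up to a M\"obius transformation.
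\end{corollary}

In Section \ref{sec9} we deduce that rigidity is local. We also show that the direction of Conjecture \ref{conj} refuted by Rajala does hold, for sets of point components, when the disks are relatively separated from the points.

We now outline the proof. The implication from (iv) to (i) is a short comparison of flux and area, of the kind used in \cite{OA2}. The main work is the converse. Given a function $u$ that violates \eqref{AC}, we construct a conformal map onto a circle domain in which \eqref{AC} does hold for a modification of $u$ with the same defect. This map cannot be M\"obius. To construct it, we place the function in a maximal family $V$ of pairwise compatible functions, and we take a limit of finitely connected circle domains adapted to $V$. If a complementary component of the limit were not round, we could produce a compatible function that is not in $V$. The obstacle is to make this function continuous at the ends. We overcome it by showing that nothing is gained by joining level arcs of $V$ at finitely many ends, because a random arc of that kind itself defines a member of $V$.

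This construction (Theorem \ref{thm:round}) contains Koebe's conjecture. A uniformization theorem that retains prescribed functions is already announced in \cite{OA1}, and we claim no priority for it. From \cite{OA1} we take the notion of compatibility, the transfer to finitely connected domains by making wedge products small, Lemma \ref{lem:null}, and the use of the duality theorem of \cite{ADS}. Section \ref{sec4} adapts an argument of Ntalampekos \cite[Lemmas 2.4 and 3.1]{N2}, which rests on Ben Yaacov's topometric Urysohn lemma \cite{BY}. The maximality argument of Sections \ref{sec6} and \ref{sec7} replaces the fusion of path laws, the four-path argument and the multivalued tests of \cite{OA1}. It is short enough to be given in full, so the proof of Theorem \ref{main} does not depend on any result of the preprints \cite{OA1,OA2,N2}.

The paper is organized as follows. Section \ref{sec2} contains preliminaries, and in Section \ref{sec3} we prove that (iv) implies rigidity. Section \ref{sec4} constructs continuous potentials and Section \ref{sec5} constructs the limit map. In Section \ref{sec6} we study random arcs, and in Section \ref{sec7} we show that the limit is a circle domain. The proof of Theorem \ref{main} is completed in Section \ref{sec8}. Section \ref{sec9} returns to Conjecture \ref{conj}.

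\section{Preliminaries and transboundary energy}\label{sec2}

Unless stated otherwise, $\Omega$ is an arbitrary domain with $\infty\in\Omega$. A conformal map is \textit{normalized} if it equals $z+O(1/z)$ near $\infty$. We write $a\lesssim b$ if $a\leq Cb$ for a constant $C$, and $|\cdot|$ for Lebesgue outer measure on $\R$.

\subsection{Topological facts}
Let $\pi\colon\Chat\to X$ be the quotient map. A \textit{cell} is a Jordan domain in $X$ whose closure omits $\infty$ and whose boundary is a smooth curve in $\Omega$. Cells and quadrilaterals are identified with their preimages in $\C$. We use the following standard facts; see \cite{M,W} and \cite[Section 3]{NY}.

\begin{enumerate}[(T1)]
\item $X$ is a topological sphere, $K$ is compact and totally disconnected, and preimages of continua under $\pi$ are continua. A conformal map of $\Omega$ identifies the ends of the two domains. Its cluster set at an end is the boundary of the corresponding component.
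\item If $N\subset X$ is open and connected, then so is $N\cap\Omega$. If $A\subset X$ is a non-degenerate continuum, then $A\cap\Omega$ is dense in $A$.
\item $K$ can be covered by finitely many arbitrarily small cells with disjoint closures. The complement of such a cover is called a \textit{core}. If a component $A$ of a compact set $\Lambda$ lies in a cell $U$, then there is a cell $U'$ with $A\subset U'\subset U$ and $\partial U'\cap\Lambda=\emptyset$. (Apply Zoretti's theorem to $\Lambda\cup K$.)
\item A closed subset of a quadrilateral that separates two opposite sides contains a continuum joining the other two.
\item If $\Lambda\subset X$ is compact and $\Lambda\cap\Omega$ has finite spherical length, then $\Lambda$ has countably many non-degenerate components, and every continuum in $\Lambda$ is locally connected.
\end{enumerate}
To see (T5), take functions $\chi_n\colon X\to[0,1]$ that separate points, are smooth in $\Omega$ and are locally constant near $K$. Put $d(x,y)=\sum c_n|\chi_n(x)-\chi_n(y)|$. If $c_n>0$ decreases fast enough, then $d$ is dominated by the spherical distance and $K$ has zero $d$-length. Thus $\Lambda$ has finite $d$-length, and \cite{AO} applies. We fix this distance $d$ on $X$.

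\subsection{Metrics and level sets}
Let $M\subset K$. An \textit{$M$-metric} is a metric whose weight $w$ vanishes off $M$, and $\Mod_M$ is the modulus defined by $M$-metrics. A family of arcs is \textit{$M$-null} if $\Mod_M$ vanishes on it, or equivalently if some $M$-metric gives all its members infinite length. The phrase \textit{almost every arc} refers to these families. For example, almost every arc avoids a given point of $\Omega$ and meets a given set of zero area in zero length. By Fuglede's theorem \cite{F}, for $u\in\T(\Omega)$ almost every arc $\gamma$ is \textit{$u$-regular}: on compact subarcs of $\gamma\cap\Omega$ the function $u$ is absolutely continuous, with derivative at most $|\nabla u|$.

We say that $\vr$ is an \textit{upper gradient} of $\varphi\colon\Omega\to\R$ on a family of arcs if $|\varphi(x)-\varphi(y)|\leq\ell_\vr(\gamma)$ for each member $\gamma$ with endpoints $x,y\in\Omega$. We also note that every point of $\Omega$ is surrounded by arbitrarily small circles of arbitrarily small $\vr$-length, because $\rho\in L^2$.

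Let $u\in\T(\Omega)$. For $z\in X$ let $I_u(z)$ be the interval of cluster values of $u$ at $z$, and put $I_u(A)=\bigcup_{z\in A}I_u(z)$. If $A$ is a continuum, then $I_u(A)$ is a compact interval. On the set $K_u\coloneqq\{e\in K:o_u(e)=0\}$, which omits only countably many ends, the value $u(e)$ is well defined. The \textit{level sets}
\[
\Lambda_u(t)\coloneqq\{z\in X:t\in I_u(z)\}
\]
are compact. The coarea formula \cite{MSZ} gives, for Borel sets $A\subset X$,
\begin{equation}\label{coarea}
\int_\R\ell_\vr(\Lambda_u(t)\cap A)\,dt=\langle\vr,\vr_u\rangle_A\coloneqq\int_{A\cap\Omega}\rho|\nabla u|+\sum_{e\in A\cap K}w(e)o_u(e).
\end{equation}
We write $\|\cdot\|_A$ for the corresponding norm. By \eqref{coarea}, almost every level set satisfies (T5) and contains no member of a given null family.

\begin{lemma}\label{lem:cover}
If $\gamma$ is a $u$-regular arc and $|u(\gamma\cap K_u)|=0$, then $|I_u(\gamma)|\leq\ell_{\vr_u}(\gamma)$.
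\end{lemma}

\begin{proof}
The interval $I_u(\gamma)$ is covered by the images of the components of $\gamma\cap\Omega$, the intervals $I_u(e)$ with $e\in\gamma\cap K\setminus K_u$, and a null set.
\end{proof}

In particular, for a quadrilateral $Q$,
\begin{equation}\label{upper}
m(Q)\leq\|\vr_u\|_Q^2\qquad\text{if } u\leq0\text{ on }E\text{ and }u\geq1\text{ on }F.
\end{equation}
The next lemma goes in the opposite direction.

\begin{lemma}\label{lem:null}
Let $\Lambda$ be as in \textup{(T5)}, and let $\nu$ be a finite Borel measure on $\Lambda$ whose restriction to $K$ is purely atomic. Suppose that $|I_u(\gamma)|\leq\nu(\gamma)$ for all arcs $\gamma\subset\Lambda$ lying in some fixed neighborhood of $K$. Then $|u(A\cap K_u)|=0$ for each non-degenerate component $A$ of $\Lambda$.
\end{lemma}

\begin{proof}
Apart from the countably many atoms of $\nu$, the set $A\cap K_u$ lies in a relatively open set $O\subset A$, inside the given neighborhood, with $\nu(O)$ as small as we wish. The components $O_j$ of $O$ are countably many and arcwise connected. Hence $|u(O\cap K_u)|\leq\sum_j\nu(O_j)=\nu(O)$.
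\end{proof}

We shall often verify the hypothesis as follows. If $o_u\leq w$ and $\vr=(\rho,w)$ is an upper gradient of $u$ on the subarcs of $\gamma$, then (T2) gives
\begin{equation}\label{three}
|I_u(\gamma)|\leq\osc_{\gamma\cap\Omega}u+2\max_{e\in\gamma\cap K}o_u(e)\leq3\ell_\vr(\gamma).
\end{equation}

\subsection{Taut functions and compatibility}

\begin{definition}
A function $v\in\T(\Omega)$ is \textit{taut} if there is a core $Y$ such that every $e\in K_v$ is joined to $Y$ by a continuum in $\Lambda_v(v(e))$. Two functions $u,v\in\T(\Omega)$ are \textit{compatible} if the set $\{(u(e),v(e)):e\in K_u\cap K_v\}\subset\R^2$ has zero area.
\end{definition}

The following is a version of Lebesgue's straightening procedure.

\begin{lemma}\label{lem:taut}
For each $u\in\T(\Omega)$ and each core $Y$ there is a taut function $v$ with $v=u$ on $Y$, $|\nabla v|\leq|\nabla u|$ a.e., and $|I_v(A)|\leq|I_u(A)|$ for all continua $A\subset X$. In particular $o_v\leq o_u$.
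\end{lemma}

\begin{proof}
Consider the functions $v$ on $\Omega$ with $v=u$ on $Y$ and $\osc_\gamma v\leq\osc_\gamma u$ for all curves $\gamma\subset\Omega$. They satisfy the two stated inequalities, the second one by (T2). They form a compact family in the locally uniform topology, so one of them, $v$, minimizes the Dirichlet integral.

Suppose that $e\in K_v$ and that the component of $\Lambda_v(v(e))$ containing $e$ misses $Y$. By (T3) there is a cell $U\ni e$, disjoint from $Y$, on whose boundary $v$ omits the value $v(e)$. We may assume that $s\coloneqq\min_{\partial U}v>v(e)$. Replacing $v$ with $\max(v,s)$ in $U$ does not increase the oscillation on any curve, and it strictly decreases the Dirichlet integral. This is a contradiction.
\end{proof}

We call $v$ a \textit{straightening} of $u$. Lemma \ref{lem:null} and Fubini's theorem give our criterion for compatibility.

\begin{lemma}\label{lem:compat}
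Let $v$ be taut and $u\in\T(\Omega)$. Suppose that for almost every $t$ the hypothesis of Lemma \ref{lem:null} holds for $u$, with $\Lambda=\Lambda_v(t)$ and some measure $\nu$. Then $u$ and all its straightenings are compatible with $v$.
\end{lemma}

\section{Absolute continuity implies rigidity}\label{sec3}

In this section we prove the implication from (iv) to (i). No continuous extension of the conformal map is needed.

\begin{proposition}\label{prop:rigid}
A circle domain that satisfies condition \textup{(iv)} of Theorem \ref{main} is rigid.
\end{proposition}

\begin{proof}
Let $f$ be a normalized conformal map of $\Omega$ onto a circle domain. Let $r_e$ be the radius of $B_e$, and let $c_e^*$ and $r_e^*$ be the center and radius of the corresponding component of the image. Extend $f$ to $\C$ by setting $f=c_e^*$ on $B_e$.

After a cut-off near $\infty$, the real and imaginary parts of $f$ belong to $\T(\Omega)$, with oscillation $2r_e^*$ at $e$. Almost every line in a given direction satisfies \eqref{AC} for both, and avoids the countably many point components with $r_e^*>0$. On such a line, each endpoint of a chord $L\cap B_e$ is a limit of points of $L\cap\Omega$. Therefore, for all $x,y\in L$,
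\[
|f(x)-f(y)|\lesssim\int_{[x,y]\cap\Omega}|f'|\,ds+\sum_{\partial B_e\cap[x,y]\neq\emptyset}r_e^* .
\]
Since $\sum r_er_e^*<\infty$, it follows that $f\in BV_{\rm loc}(\C)$ and that, outside $\Omega$, the measure $Df$ is carried by the boundary circles. By \cite[Theorem 3.77]{AFP}, on $\partial B_e$ it equals $(f^+-c_e^*)\otimes n\,d\Hau$, where $n$ is the outer normal and $f^+$ is the outer trace. The values of $f$ near $B_e$ are close to the corresponding image component, so $|f^+-c_e^*|\leq r_e^*$.

Let $\Delta=B(0,R)$ be a large disk. The flux of $f$ through $\partial\Delta$ is $2\pi R^2$, and the divergence of $f$ in $\Omega$ is $2\re f'$. Hence
\[
2\pi R^2\leq\int_{\Delta\cap\Omega}2\re f'+2\pi\sum_e r_er_e^* .
\]
On the other hand, the curve $f(\partial\Delta)$ encloses an area of at most $\pi R^2$, by the area theorem. Thus
\[
\int_{\Delta\cap\Omega}(|f'|^2+1)\leq2\pi R^2-\pi\sum_e\bigl((r_e^*)^2+r_e^2\bigr).
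\]
Combining the two inequalities, we obtain
\[
\int_{\Delta\cap\Omega}|f'-1|^2\leq-\pi\sum_e(r_e-r_e^*)^2\leq0 .
\]
So $f$ is the identity.
\end{proof}

\section{Continuous potentials}\label{sec4}

The distance function of a metric need not belong to $\T(\Omega)$, since it may oscillate at uncountably many ends. Here we give a condition under which this can be repaired. Fix $M\subset K$. In this section all metrics are $M$-metrics and null means $M$-null.

Let $\G$ be a family of arcs in $X$ with endpoints in $\Omega$. We assume that $\G$ contains every arc with endpoints in $\Omega$ that is covered by a compact subset of $\Omega$ and finitely many members of $\G$. Let $\G_n$ be the family of arcs with endpoints in $\Omega$ that have a set $J\subset K$ of at most $n$ \textit{junctions}, meaning that all subarcs with endpoints in $\Omega$ that avoid $J$ belong to $\G$.

\begin{definition}
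The family $\G$ is \textit{stable} if an upper gradient of a function on $\G$ is always an upper gradient of that function on almost every arc of $\bigcup_n\G_n$.
\end{definition}

For example, the arcs that contain only countably many ends form a stable family, since in that case $\G_n=\G$.

\begin{proposition}\label{prop:ury}
Let $\G$ be stable, and let $\vr$ be an upper gradient on $\G$ of a bounded function $\varphi$. Let $A_0,A_1\subset\Omega$ be non-empty compact sets with $\varphi\leq0$ on $A_0$ and $\varphi\geq c$ on $A_1$, and let $0<\eps<c$. Then there are a metric $\vr'=(\rho',w')\geq\vr$ with $\|\vr'-\vr\|<\eps$ and a function $u\in\T(\Omega)$ such that
\begin{enumerate}[\upshape(a)]
\item $u=0$ on $A_0$ and $u=c-\eps$ on $A_1$,
\item $\vr'$ is an upper gradient of $u$ on $\G$,
\item $|\nabla u|\leq\rho'$ a.e.\ and $o_u\leq w'$.
\end{enumerate}
\end{proposition}

\begin{proof}
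Let $\sigma\geq0$ be a symmetric function on $X\times X$. A \textit{chain} is a finite sequence of points of $\Omega$ in which each step is either an arc of $\G$, with cost its length, or a \textit{jump} from $x$ to $y$, with cost $\sigma(x,y)$. Let $\Phi[\vr,\sigma](x)$ be the infimum of the costs of chains from $A_0$ to $x$. This function vanishes on $A_0$, has upper gradient $\vr$ on $\G$, and its increments are bounded by $\sigma$.

Fix numbers $c=b_0>b_1>\dots>c-\eps$. We construct increasing metrics $\vr_k$, decreasing positive continuous functions $\sigma_k$, and functions $\varphi_k$, such that $\varphi_k\leq0$ on $A_0$, $\varphi_k\geq b_k$ on $A_1$, $|\varphi_k(x)-\varphi_k(y)|\leq\sigma_k(x,y)$, and $\vr_k$ is an upper gradient of $\varphi_k$ on $\G$. We start with $\varphi_0=\varphi$, $\vr_0=\vr$ and a large constant $\sigma_0$.

Suppose that stage $k$ is done. By stability, there is $\vr_{k+1}=(\rho_{k+1},w_{k+1})\geq\vr_k$ with $\|\vr_{k+1}-\vr_k\|<2^{-k-2}\eps$ that is an upper gradient of $\varphi_k$ on \textit{all} arcs of $\G_1$. Put
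\begin{align*}
W_k(z)&=2^{-k}+\sup_{e\in K}\bigl(w_{k+1}(e)-k\,d(z,e)\bigr)_+,\\
\sigma^\lambda(x,y)&=\min\bigl\{\sigma_k(x,y),\ \max(W_k(x),W_k(y))+\lambda d(x,y)\bigr\}.
\end{align*}
We claim that $\Phi[\vr_{k+1},\sigma^\lambda]\geq b_{k+1}$ on $A_1$ when $\lambda$ is large. For such a $\lambda$ we then set $\sigma_{k+1}=\sigma^\lambda$ and $\varphi_{k+1}=\Phi[\vr_{k+1},\sigma^\lambda]$.

Assuming the claim, let $\vr'=\lim\vr_k$ and $u=\min\{c-\eps,\Phi[\vr',\inf_k\sigma_k]\}$. A chain has finitely many jumps, so (a) holds, and (b) is clear. The oscillation of $u$ at $z\in X$ is at most $\inf_kW_k(z)$. This is at most $w'(z)$ if $z\in K$ and is zero if $z\in\Omega$, because $w'$ is square summable. Thus $u$ is continuous in $\Omega$, and (c) follows.

It remains to prove the claim. Lengths below refer to $\vr_{k+1}$. Suppose that $\lambda_n\to\infty$ and that for each $n$ there is a chain from $A_0$ to $A_1$ of cost less than $b_{k+1}$. We may merge consecutive arcs. The cost of a jump is bounded below, so the number of steps is bounded. After passing to a subsequence, all chains have the same number of steps, the $i$th vertex converges to some $z_i\in X$, and the cost of each step converges. We may also assume that the $i$th step is always an arc, always an \textit{old} jump of cost $\sigma_k$, or always a \textit{new} jump. For a new jump we have $z_{i-1}=z_i$, and the limiting cost is at least $W_k(z_i)$.

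Consider a step consisting of arcs $\gamma_n$ whose endpoints converge to distinct points $z,z'$. Call such a step \textit{long}. Choose nested Jordan neighborhoods shrinking to $z$ and to $z'$, those of $z$ having closures disjoint from those of $z'$, and all having disjoint boundaries in $\Omega$. Enumerate the boundaries as $C_j$, $j\in\Z$, in order from $z$ to $z'$. Let $p_{n,j}$ be the first point of $\gamma_n$ on $C_j$ if $C_j$ surrounds $z$, and the last such point if $C_j$ surrounds $z'$. Along a subsequence, $p_{n,j}\to p_j\in C_j$, and the lengths of the subarcs from $p_{n,j}$ to $p_{n,j+1}$ converge, for every $j$. The sum of these limits is at most the limiting cost of the step.

Surround the points $p_j$ by tiny circles in $\Omega$ of arbitrarily small total length. For each $j$, take the subarc from $p_{n,j}$ to $p_{n,j+1}$ with $n=n(j)$ so large that it meets the circles around $p_j$ and $p_{j+1}$ and has nearly the limiting length. These circles and subarcs form a connected \textit{route}, whose two tails converge to $z$ and $z'$. Its total length exceeds the limiting cost by as little as we wish. Hence $\varphi_k$ has limits along the circles of the two tails, and these limits differ by at most the length of the route.

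If a tail converges to a point $z\in\Omega$, then the limit along it is $\varphi_k(z)$, because all arcs in $\Omega$ belong to $\G$. If two tails converge to the same end $z$, then together with $z$ they contain arcs of $\G_1$ joining them, of length $w_{k+1}(z)+o(1)$. So the two limits differ by at most $w_{k+1}(z)\leq W_k(z)$. Finally, any limit values of $\varphi_k$ at two points $z,z'$ differ by at most $\sigma_k(z,z')$.

Now follow the points $z_i$ from $A_0$ to $A_1$, keeping only the long steps and the old jumps; the other steps are stationary in the limit. Two long steps with no old jump between them are separated by a new jump, which pays for the transition. Adding up the estimates gives $b_k\leq b_{k+1}$, a contradiction.
\end{proof}

We also need a version for a quadrilateral $Q$. Reflection across $\partial Q$ gives a retraction $r$ of a neighborhood of $Q$ onto $Q$ that maps an outer collar in $\Omega$ bi-Lipschitzly onto an inner collar in $\Omega$. Let $\chi$ be a smooth cut-off that is supported in this neighborhood and equals $1$ near $Q$. We extend a function $\varphi\colon Q\cap\Omega\to[0,1]$ to $\Omega$ by
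\begin{equation}\label{extend}
\min(\varphi\circ r,\chi),
\end{equation}
understood to be $0$ where $\chi=0$.

\begin{corollary}\label{cor:ury}
Let $\G$ be stable. Suppose that every arc of $\G$ that joins $E$ to $F$ in $Q$ has $\vr$-length at least $1$. Then for each $\eps>0$ there is $u\in\T(\Omega)$ with $u=0$ on $E$, $u=1$ on $F$, and $\|\vr_u\|_Q\leq\|\vr\|+\eps$.
\end{corollary}

\begin{proof}
Let $\varphi$ be the $\vr$-distance from $E$ along arcs of $\G$ in $Q$, truncated at $1$. Its extension \eqref{extend} has an upper gradient on $\G$ that agrees with $\vr$ in the interior of $Q$. Apply Proposition \ref{prop:ury} and rescale.
\end{proof}

\section{Compatible families}\label{sec5}

Our aim in this section is to find one conformal map that makes all members of a compatible family absolutely continuous up to jumps across disks. We begin with finitely many functions and finitely many disks.

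\begin{lemma}\label{lem:transfer}
Let $v_1,\dots,v_m\in\T(\Omega)$ be pairwise compatible. Let $Y_0$ be a core, let $S_0\subset K$ be finite, and let $\eta>0$. Then there are a core $Y\supset Y_0$, a finite set of ends $S\supset S_0$, cells $H_e\ni e$ \textup($e\in S$\textup) with closures disjoint from each other and from $Y$, a homeomorphism $g$ of $\Chat$, and continuous functions $\tilde v_i$ on $G\coloneqq\Chat\setminus\bigcup H_e$, such that
\begin{enumerate}[\upshape(a)]
\item $g$ is conformal and normalized in the interior of $Y$, and each $g(H_e)$ is a round disk,
\item $\tilde v_i=v_i$ on $Y$, and $\tilde v_i\circ g^{-1}$ is a Sobolev function in the interior of $g(G)$ whose Dirichlet integral over $g(G\setminus Y)$ is less than $\eta$,
\item $\sum_{e\in S}\bigl(\osc_{\partial H_e}\tilde v_i-o_{v_i}(e)\bigr)_+^2<\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to obtain the bounds with a constant depending on $m$. Choose $Y$ and enlarge $S_0$ so that
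\[
\sum_i\Bigl(\int_{\Omega\setminus Y}|\nabla v_i|^2+\sum_{e\notin S_0}o_{v_i}(e)^2\Bigr)<\eta .
\]
Let $\chi$ be a smooth cut-off that equals $0$ on $Y$ and $1$ near $K$. Choose $\eps>0$ with $\eps^2(\#S_0+\int|\nabla\chi|^2)<\eta$.

Let $Z_i=s_i+\eps\Z$, where the shifts $s_i$ are independent and uniform in $[0,\eps]$. For $0<\delta<\eps$, let $T_i\colon\R\to\R$ be the continuous function that fixes $Z_i$, has slope $\eps/\delta$ on the intervals of length $\delta$ centered at the points of $Z_i$, and has slope $0$ elsewhere. Then $|T_i(t)-t|\leq\eps/2$ and $\E\,T_i'(t)=1$. Put $\tilde v_i=v_i+\chi(T_i(v_i)-v_i)$, so that
\[
|\nabla\tilde v_i|\leq(1+T_i'(v_i))|\nabla v_i|+\eps|\nabla\chi| .
\]
By independence, the quantity $J_\delta\coloneqq\sum_{i<k}\int_{\Omega\setminus Y}|\nabla\tilde v_i||\nabla\tilde v_k|$ satisfies $\E J_\delta\lesssim\eta$.

Call an end $e$ \textit{heavy} if $I_{v_i}(e)$ meets $Z_i$ for at least two indices $i$. By compatibility, almost surely every heavy end lies in the countable set $\bigcup_i(K\setminus K_{v_i})$. Hence the expected number of heavy ends outside $S_0$ is at most
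\[
\eps^{-2}\sum_{e\notin S_0}\sum_{i<k}o_{v_i}(e)o_{v_k}(e)\lesssim\eta\eps^{-2}.
\]
Let $S$ consist of $S_0$ and the heavy ends. By Fatou's lemma we can fix the shifts so that $\eps^2\#S\lesssim\eta$ and $\liminf_{\delta\to0}J_\delta\lesssim\eta$. Choose the cells $H_e$ so small that $\osc_{\partial H_e}v_i\leq o_{v_i}(e)+\eps$. Then (c) holds for every $\delta$.

The remaining ends are not heavy. So they can be covered by finitely many further cells $U\subset\{\chi=1\}$, with closures disjoint from each other and from those of the $H_e$, such that in each $U$ all but one of the functions $v_i$ stay a positive distance from $Z_i$. Fix $\delta$ with $J_\delta\lesssim\eta$, so small that all but one of the $\tilde v_i$ are constant in each $U$. In $U$, multiply the exceptional function by a cut-off that equals $1$ near $\partial U$ and $0$ near $K$. This does not change $J_\delta$, and now each $\tilde v_i$ extends to a continuous Sobolev function on $G$.

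Let $P=\sum_i\nabla\tilde v_i\otimes\nabla\tilde v_i$. On $G\setminus Y$ use the conformal structure of the matrix $P_\kappa=P+\kappa(\tr P)\,\mathrm{Id}$ where $P\neq0$, and use the standard structure everywhere else. For $\kappa>0$ this structure has bounded dilatation. With respect to it, the sum of the energy densities of the $\tilde v_i$ is
\[
\tr(P_\kappa^{-1}P)\sqrt{\det P_\kappa}\leq2\sqrt{\det P_\kappa}\leq2\sum_{i<k}|\nabla\tilde v_i||\nabla\tilde v_k|+2\sqrt{\kappa+\kappa^2}\,\tr P .
\]
For small $\kappa$, its integral over $G\setminus Y$ is $\lesssim\eta$. The measurable Riemann mapping theorem, followed by Koebe's theorem for finitely connected domains, now provides $g$.
\end{proof}

\begin{proposition}\label{prop:limit}
Let $V\subset\T(\Omega)$ be any family of pairwise compatible functions. Then there are a normalized conformal map $f\colon\Omega\to\Omega^*$ and closed disks $D_e$, possibly points, contained in the corresponding complementary components of $\Omega^*$, with the following property. For each $v\in V$ and each direction, the function $v^*=v\circ f^{-1}$ satisfies
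\begin{equation}\label{lines}
|v^*(x)-v^*(y)|\leq\int_{[x,y]\cap\Omega^*}|\nabla v^*|\,ds+\sum_{D_e\cap[x,y]\neq\emptyset}o_v(e)\qquad(x,y\in L\cap\Omega^*)
\end{equation}
on almost every line $L$ in that direction.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:transfer} to all finite subsets of $V$ and all $Y_0,S_0,\eta$. This gives a net of maps $g$. By the normalization, all the disks $g(H_e)$ eventually lie in a fixed bounded set. Along a subnet, $g$ converges locally uniformly in $\Omega$ to a normalized conformal map $f$, and $g(\overline{H_e})$ converges to a disk $D_e$ for every $e\in K$. For any cell $U\ni e$, the disk $g(H_e)$ is eventually enclosed by $g(\partial U)$. Hence $D_e$ lies in the component corresponding to $e$.

Fix $v\in V$. From the subnet, extract a sequence $g_n\to f$, with disks $D_{e,n}$ and functions $v_n=\tilde v\circ g_n^{-1}$, such that the cores exhaust $\Omega$, $\eta_n\to0$, and $D_{e,n}\to D_e$ for the countably many $e\notin K_v$. On almost every line, $v_n$ satisfies the analogue of \eqref{lines} with the disks $D_{e,n}$ and the weights $\osc_{\partial D_{e,n}}v_n$.

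Extend all gradients by zero. Then $|\nabla v_n|\to|\nabla v^*|$ in $L^2_{\rm loc}(\Omega^*)$, and by (b) also in $L^2(\C)$. The radii of the disks are bounded in $\ell^2$. So (c) and the Cauchy--Schwarz inequality show that
\[
\sum_e\Bigl(\mathbf 1_{\{D_{e,n}\cap L\neq\emptyset\}}\osc_{\partial D_{e,n}}v_n-\mathbf 1_{\{D_e\cap L\neq\emptyset\}}o_v(e)\Bigr)_+
\]
tends to $0$ in $L^1$, as a function of the line $L$ in the given direction. Moreover, $\sum_{D_e\cap L\neq\emptyset}o_v(e)<\infty$ for almost every $L$. Passing to a subsequence and to the limit on almost every line, we get \eqref{lines}.
\end{proof}

\section{Random arcs and stability}\label{sec6}

Throughout this section, $V$ is a \textit{maximal} family of pairwise compatible taut functions. We show that the level sets of $V$ generate a stable family of arcs.

\subsection{The family \texorpdfstring{$\G$}{G}}
Call a quadrilateral \textit{rational} if its sides are polygonal arcs with rational vertices.

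\begin{lemma}\label{lem:frame}
Let $\gamma\subset X\setminus\{\infty\}$ be an arc with endpoints $x,y\in\Omega$. Then there is a rational quadrilateral $Q$, with $E$ and $F$ in any given neighborhoods of $x$ and $y$, such that a subarc of $\gamma$ joins $E$ to $F$ in $Q$.
\end{lemma}

\begin{proof}
Take small closed rational squares in $\Omega$ around $x$ and $y$, and a subarc $\gamma'$ that joins them and meets them only at its endpoints. The union of these three sets does not separate $X$. By (T2), we can join the two squares to the exterior of a large square by thin disjoint polygonal strips in $\Omega\setminus\gamma'$. Let $Q$ be the closure of the complement of the small squares, the strips and this exterior. Let $E$ and $F$ be short boundary arcs containing the endpoints of $\gamma'$.
\end{proof}

For $v\in V$ and rational $Q$, let $\A(Q,v)$ be the set of metrics $\vr$ such that, for almost every $t$, each arc in $\Lambda_v(t)$ joining $E$ to $F$ has $\vr$-length at least $1$. By \eqref{coarea}, this set is closed in the norm $\|\cdot\|$.

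Let $M_0\subset K$ be any countable set. We choose countable sets $V_0\subset V$ and $M\supset M_0$ such that $K\setminus K_v\subset M$ for all $v\in V_0$ and such that, for $M$-metrics $\vr$ and rational $Q$,
\begin{equation}\label{dense}
\vr\in\A(Q,v)\text{ for all }v\in V_0\quad\Longrightarrow\quad\vr\in\A(Q,v)\text{ for all }v\in V.
\end{equation}
This is done by induction. Given $M_k$, consider the balls of rational radius centered at a countable dense set of $M_k$-metrics. For each such ball and each $Q$, put in $V_0$ one function $v$ for which $\A(Q,v)$ misses the ball, if there is one. Add the sets $K\setminus K_v$ to $M_k$ to obtain $M_{k+1}$, and let $M=\bigcup M_k$. From now on null means $M$-null.

For $v\in V_0$, fix a Borel set of full measure consisting of \textit{good} levels $t$, for which $\Lambda_v(t)\cap\{\nabla v=0\}$ has zero length. Let $\G$ be the family of arcs with endpoints in $\Omega$ that are covered by a core and finitely many good level sets of functions in $V_0$. It satisfies the standing assumption of Section \ref{sec4}.

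The families $\G_n$ are analytic subsets of the space of paths $[0,1]\to X$. Indeed, the inclusion of a subarc in a union of level sets of given functions and a given core is a closed condition on the path and the levels. It has to be tested only on rational parameter intervals, and the junction times are removed by a projection.

\begin{lemma}\label{lem:generic}
Fix $n\geq0$.
\begin{enumerate}[\upshape(a)]
\item If $S\subset K\setminus M$ is finite, then almost every $\gamma\in\G_n$ contains at most $n$ points of $S$.
\item If $v'\in V$, then $|v'(\gamma\cap K_{v'})|=0$ for almost every $\gamma\in\G_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N_v\subset\R$, $v\in V_0$, be null sets. By the coarea formula, the set of points of $\Omega$ where $v\in N_v$ and $\nabla v\neq0$ has zero area. So almost every arc meets all good level sets $\Lambda_v(t)$ with $t\in N_v$ in zero length. Suppose that a subarc of such an arc is covered by finitely many good level sets. By (T2), those with $t\notin N_v$ cover a dense subset of it, and hence all of it. We conclude that, for almost every $\gamma\in\G_n$, the set $\gamma\cap K$ is covered by the junctions and countably many sets $\Lambda_v(t)$ with $v\in V_0$ and $t\notin N_v$.

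For (a), take $N_v=v(S)$. For (b), let $N_v$ be the set of $t$ with $|v'(\Lambda_v(t)\cap K_{v'})|>0$. This is a null set by compatibility and Fubini's theorem.
\end{proof}

\subsection{From random arcs to functions}
We use the following consequence of a theorem of Ambrosio, Di Marino and Savar\'e.

\begin{theorem}[{\cite[Theorem 5.1]{ADS}}]\label{thm:ADS}
Let $\mathfrak m$ be a finite Borel measure on a Polish space, and let $\Sigma$ be an analytic set of finite Borel measures on that space. Suppose that
\[
\mu\coloneqq\inf\Bigl\{\int h^2\,d\mathfrak m:\ h\geq0,\ \int h\,d\sigma\geq1\text{ for all }\sigma\in\Sigma\Bigr\}\in(0,\infty).
\]
Then for each $\eps>0$ there is a probability measure on $\Sigma$ whose barycenter has a density $\tau$ with respect to $\mathfrak m$ satisfying $\int\tau^2\,d\mathfrak m\leq\mu^{-1}+\eps$.
\end{theorem}

The next proposition is where maximality enters.

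\begin{proposition}\label{prop:law}
Let $Q$ be a quadrilateral and let $\Gamma\subset\G_n$ be an analytic family of arcs joining $E$ to $F$ in $Q$, with $\mu=\Mod_M\Gamma>0$. Then there is $v\in V$ with $v=0$ on $E'$ and $v=1$ on $F'$ such that
\begin{equation}\label{pair}
\langle\vr,\vr_v\rangle_Q\leq\sup_{\gamma\in\Gamma}\ell_\vr(\gamma)\qquad\text{for every metric }\vr .
\end{equation}
If $n=0$ and $\eps>0$, we may also require that $\|\vr_v\|_Q^2\leq\mu^{-1}+\eps$.
\end{proposition}

\begin{proof}
We may assume that the arcs have finite length in $\Omega$. Choose summable numbers $c_e>0$, $e\in M$. Associate to $\gamma$ the measure $\Hau|_{\gamma\cap\Omega}+\sum_{e\in\gamma\cap M}c_e\delta_e$. This measure is a Borel function of $\gamma$, and its support is $\gamma$. Apply Theorem \ref{thm:ADS}, with $\mathfrak m$ equal to area on $Q\cap\Omega$ plus $\sum_{e\in Q\cap M}c_e^2\delta_e$. We obtain a random arc $\gamma\in\Gamma$ and a function $\tau$ such that, with $a(e)\coloneqq\Prob(e\in\gamma)$,
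\[
\E\,\ell_\vr(\gamma)=\int_{Q\cap\Omega}\rho\tau+\sum_{e\in K}w(e)a(e),\qquad\int\tau^2+\sum_{e\in M}a(e)^2\leq\mu^{-1}+\eps .
\]
In particular, null families have probability zero. Lemma \ref{lem:generic}(a) gives $\sum_{e\notin M}a(e)\leq n$. Thus $a$ is square summable on \textit{all} of $K$.

For $x\in Q\cap\Omega$, let $\theta(x)$ be the probability that $x$ cannot be joined to $E'$ in $Q\setminus\gamma$. Points of $\Omega$ are almost surely avoided by $\gamma$, so $\theta=0$ on $E'$; also $\theta=1$ on $F'$. The oscillation of $\theta$ on a connected subset of $Q$ is at most the probability that $\gamma$ meets this subset. Therefore $\theta$ is continuous, and
\begin{equation}\label{hit}
|I_\theta(A)|\leq\Prob(\gamma\cap A\neq\emptyset)\leq\E\,\#(\gamma\cap A)
\end{equation}
for continua $A\subset Q$. In particular $o_\theta\leq a$. By \eqref{hit}, the variation of $\theta$ on a segment $J\subset Q\cap\Omega$ is at most $\E\,\#(\gamma\cap J)$. Integrating over parallel segments, we see that each directional derivative of $\theta$ is a measure dominated by $\tau$ times area. So $\theta$ is a Sobolev function with $|\nabla\theta|\leq\tau$. Its extension \eqref{extend} belongs to $\T(\Omega)$ and vanishes near the ends outside $Q$.

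Let $v'\in V$. For $t\in\R$, consider the measure $\nu_t(A)=\E\,\#(\gamma\cap A)$ on $\Lambda_{v'}(t)$. By Lemma \ref{lem:generic}(b), we have $\nu_t(K_{v'})=0$ for almost every $t$. Since $\gamma$ is almost surely $v'$-regular,
\[
\int_\R\nu_t(\Lambda_{v'}(t))\,dt\leq\E\,\ell_{\vr_{v'}}(\gamma)<\infty .
\]
By \eqref{hit} and Lemma \ref{lem:compat}, every straightening of $\theta$ is compatible with $v'$.

Let $v$ be a straightening of $\theta$ with respect to a core containing $\partial Q$. It is compatible with all members of $V$, so $v\in V$ by maximality. Since $\vr_v\leq(\tau,a)$ in $Q$, the stated inequalities follow.
\end{proof}

\begin{proposition}\label{prop:stable}
The family $\G$ is stable. Moreover, if an $M$-metric $\vr$ is an upper gradient of $\varphi$ on $\G$ and $v\in V$, then for almost every $t$ it is an upper gradient of $\varphi$ on all arcs in $\Lambda_v(t)$.
\end{proposition}

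\begin{proof}
Let $\vr$ be an $M$-metric that is an upper gradient of $\varphi$ on $\G$. Call an arc $\gamma$ with endpoints $x,y\in\Omega$ \textit{bad} if $\ell_\vr(\gamma)<|\varphi(x)-\varphi(y)|$. Arcs through $\infty$ can be ignored.

Given a bad arc, choose rationals $c,c'$ with $\ell_\vr(\gamma)<c<c'<|\varphi(x)-\varphi(y)|$. On a tiny circle of tiny length around $x$, the function $\varphi$ is close to $\varphi(x)$, because the circle is joined to $x$ by a short subarc of $\gamma$ in $\Omega$. The same holds at $y$. Apply Lemma \ref{lem:frame} with $E$ and $F$ inside two such circles. Every arc of $\G$ from $E$ to $F$ meets both circles, so it has length at least $c'$. By \eqref{dense},
\begin{equation}\label{adm}
\vr/c'\in\A(Q,v)\qquad\text{for all }v\in V.
\end{equation}
Thus each bad arc contains an arc of length at most $c$ joining $E$ to $F$ in $Q$, for one of the countably many triples $(Q,c,c')$ with $c<c'$ that satisfy \eqref{adm}. This proves the second assertion.

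Suppose that the bad arcs in some $\G_n$ do not form a null family. Then, for one of these triples, the arcs of $\G_n$ of length at most $c$ that join $E$ to $F$ in $Q$ form an analytic family of positive modulus. Let $v$ be given by Proposition \ref{prop:law}. By (T4) and (T5), for almost every $t\in(0,1)$ the set $\Lambda_v(t)\cap Q$ contains an arc joining $E$ to $F$. Now \eqref{adm}, \eqref{coarea} and \eqref{pair} give $c'\leq\langle\vr,\vr_v\rangle_Q\leq c$, a contradiction.
\end{proof}

\section{The limit is a circle domain}\label{sec7}

We can now prove the uniformization theorem on which the necessity of our conditions rests.

\begin{theorem}\label{thm:round}
Let $\Omega$ be a domain with $\infty\in\Omega$ and let $v_0\in\T(\Omega)$ be taut. Then there is a normalized conformal map $f$ of $\Omega$ onto a circle domain in which $v_0\circ f^{-1}$ satisfies \eqref{AC} on almost every line in each direction.
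\end{theorem}

\begin{proof}
By Zorn's lemma, $v_0$ belongs to a maximal family $V$ of pairwise compatible taut functions. Let $f$ and $D_e$ be given by Proposition \ref{prop:limit}. Tautness and compatibility are conformally invariant, so we may replace $\Omega$ with $f(\Omega)$ and assume that $f$ is the identity. We have to show that $B_e=D_e$ for all $e$. Let $w_0(e)=\diam D_e$, which is square summable. Take $M$ and $\G$ from Section \ref{sec6}, with $M_0=\{w_0>0\}$.

We first claim that almost every $\gamma\in\G$, with endpoints $x$ and $y$, satisfies
\begin{equation}\label{euclid}
|x-y|\leq\Hau(\gamma\cap\Omega)+\sum_{e\in\gamma\cap K}w_0(e).
\end{equation}
Suppose not. By Lemma \ref{lem:frame}, there are a rational quadrilateral $Q$ and numbers $c<c'$ with the following two properties. The sides $E$ and $F$ are separated by a straight strip of width $c'$. The arcs of $\G$ that join $E$ to $F$ in $Q$, and for which the right side of \eqref{euclid} is at most $c$, form a family of positive modulus. Let $v$ be given by Proposition \ref{prop:law}. Each line in the strip contains a segment that joins $E'$ to $F'$ in $Q$. Integrating \eqref{lines} over these segments and using \eqref{pair}, we get
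\[
c'\leq\int_{Q\cap\Omega}|\nabla v|+\sum_{e\in Q\cap K}w_0(e)o_v(e)\leq c .
\]
This contradiction proves \eqref{euclid}.

Now suppose that $B_b\neq D_b$ for some end $b$, so that $\diam B_b>w_0(b)$. After a rotation, the projection of $B_b$ to the real axis contains non-degenerate closed intervals $J_0<J_1$ at distance $c=w_0(b)+6\kappa$, for some $\kappa>0$. Let $\Delta$ be an open disk containing $\Chat\setminus\Omega$. Let $\varphi$ be a compactly supported $1$-Lipschitz function that equals $\re z-\max J_0$ in $\Delta$. By \eqref{euclid}, $\varphi$ has an upper gradient $\vr=(\rho,w)$ on all of $\G$ that is an $M$-metric with $w(b)\leq w_0(b)+\kappa$.

For a vertical segment $J\subset\Delta$, put
\[
\lambda_\vr(J)\coloneqq\int_{J\cap\Omega}\rho\,ds+\sum_{D_e\cap J\neq\emptyset}w(e).
\]
For any metric, the integral of this quantity over the vertical chords of $\Delta$ is at most a constant times the norm of the metric. For $t\in J_0\cup J_1$, let $\zeta_t$ be the highest point of $B_b$ with real part $t$. Since $B_b$ is a component of $\Chat\setminus\Omega$, points of $\Omega$ accumulate at $\zeta_t$ from directly above. Hence for almost every $t$ there is such a point $y_t\in\Delta$ with $\lambda_\vr((\zeta_t,y_t])<\kappa$. For $i=0,1$, choose a compact set $A_i\subset\Omega\cap\Delta\cap\{\re z\in J_i\}$ that contains $y_t$ for a set of $t$ of positive outer measure.

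Apply Proposition \ref{prop:ury} with a small $\eps<\kappa/2$ to obtain $\vr'$ and $u$. Let $v$ be a straightening of $u$ with respect to a core containing $A_0\cup A_1$. By Proposition \ref{prop:stable}, \eqref{three} and Lemma \ref{lem:compat}, the function $v$ is compatible with all members of $V$. Therefore $v\in V$, and $v$ satisfies \eqref{lines}.

If $\eps$ is small enough, Chebyshev's inequality gives, for $i=0,1$, a point $y_t\in A_i$ such that $\lambda_{\vr'}((\zeta_t,y_t])<2\kappa$ and such that \eqref{lines} holds for $v$ on the vertical line through $y_t$. Thus $v$ has a cluster value at $b$ within $2\kappa$ of $v(y_t)$. It follows that
\[
w_0(b)+2\kappa-\eps=c-\eps-4\kappa\leq o_v(b)\leq w'(b)\leq w_0(b)+\kappa+\eps,
\]
which is impossible.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec8}

We first prove the inequality that holds in every domain.

\begin{proposition}\label{prop:upper}
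In any domain, $m(Q)\,m'(Q)\leq1$ for every quadrilateral $Q$.
\end{proposition}

\begin{proof}
Take any $V$, $M$ and $\G$ as in Section \ref{sec6}. Let $\Gamma$ be the family of all arcs of $\G$ that join $E$ to $F$ in $Q$. It contains all such arcs that lie in $\Omega$, so $\mu=\Mod_M\Gamma\in(0,\infty)$. Proposition \ref{prop:stable}, Corollary \ref{cor:ury} and \eqref{upper} give $m(Q)\leq\mu$. Proposition \ref{prop:law} with $n=0$, together with \eqref{upper} for the other pair of sides, gives $m'(Q)\leq1/\mu$.
\end{proof}

For the rest of the proof, $\Omega$ is a circle domain. Then the image under $\pi$ of a line segment is an arc or a point, and \eqref{AC} says that $\vr_u$ is an upper gradient of $u$ on such arcs. The implication (iv)$\Rightarrow$(i) is Proposition \ref{prop:rigid}, and (ii)$\Rightarrow$(iii) is trivial. Three implications remain.

\subsection{Rigidity implies (iv)}
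Suppose that $u$ violates \eqref{AC} on a set of parallel lines of positive outer measure. Then there is a core $Y$ such that this remains true with $x,y\in Y$. A straightening $v_0$ of $u$ with respect to $Y$ agrees with $u$ on $Y$ and has $\vr_{v_0}\leq\vr_u$, so it also violates \eqref{AC} on such a set of lines. The normalized map of Theorem \ref{thm:round} is therefore not the identity, and $\Omega$ is not rigid.

\subsection{Condition (iv) implies (ii)}

\begin{lemma}\label{lem:lusin}
If \textup{(iv)} holds, then any two taut functions $u,v$ are compatible.
\end{lemma}

\begin{proof}
Write $\vr=(\rho,w)=\vr_u+\vr_v$ and $h=(u,v)$. Let $Z\subset\C$ be the set of point components at which $w=0$. There are only countably many disks, so it suffices to show that $h(Z)$ has zero area. Given $\eta>0$, choose a finite set $S\subset K$ and a core $Y$, valid in the definition of tautness for both functions, such that $\int_{\Omega\setminus Y}\rho^2+\sum_{e\notin S}w(e)^2<\eta$. Outer measure is continuous along increasing unions. So it is enough to show that $h(Z')$ has outer area $\lesssim\eta$ whenever $Z'\subset Z$ has positive distance from $\bigcup_{e\in S}B_e$.

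Consider the squares $R$ of a grid of mesh $\delta$ that meet $Z'$. For small $\delta$, the doubles $2R$ avoid $Y$ and $\bigcup_{e\in S}B_e$. Call a component \textit{small} if its diameter is less than $\delta$, and \textit{large} otherwise. By averaging, there is a concentric square $R'$ between $R$ and $2R$ such that \eqref{AC} holds for $u$ and $v$ on its sides and
\[
a_R\coloneqq\int_{\partial R'\cap\Omega}\rho\,ds+\sum_{\substack{B_e\text{ small}\\B_e\cap\partial R'\neq\emptyset}}w(e)\lesssim\frac1\delta\int_{2R\cap\Omega}\rho+\frac1\delta\sum_{\substack{B_e\text{ small}\\B_e\cap2R\neq\emptyset}}w(e)\diam B_e .
\]
The small disks that meet $2R$ have total area $\lesssim\delta^2$. The Cauchy--Schwarz inequality and bounded overlap therefore give $\sum_Ra_R^2\lesssim\eta$.

If $z\in Z'\cap R$, then tautness implies that $u(z)\in I_u(\pi(\partial R'))$ and $v(z)\in I_v(\pi(\partial R'))$. By \eqref{three}, these intervals have length $\lesssim\ell_\vr(\pi(\partial R'))$. Only a bounded number of large disks meet $\partial R'$. If all of them have weight at most $a_R$, then $\diam h(Z'\cap R)\lesssim a_R$. Otherwise let $B_e$ be the one of largest weight. Then $h(Z'\cap R)$ lies within distance $\lesssim w(e)$ of the rectangle $I_u(e)\times I_v(e)$, which does not depend on $R$. Altogether, the outer area of $h(Z')$ is $\lesssim\sum_Ra_R^2+\sum_{e\notin S}w(e)^2\lesssim\eta$.
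\end{proof}

Let $Q$ be a quadrilateral and $\eps>0$. Apply Corollary \ref{cor:ury} to the arcs with countably many ends, with $M=K$, and then apply Lemma \ref{lem:taut}. We obtain taut functions $u$ and $v$, equal to $0$ and $1$ on $E,F$ and on $E',F'$ respectively, with $\|\vr_u\|_Q^2\leq m(Q)+\eps$ and $\|\vr_v\|_Q^2\leq m'(Q)+\eps$.

For almost every $t\in(0,1)$, the set $\Lambda_u(t)\cap Q$ contains an arc joining $E'$ to $F'$. This arc is $v$-regular, and by Lemma \ref{lem:lusin} the function $v$ maps its intersection with $K_v$ to a null set. By Lemma \ref{lem:cover}, the arc has $\vr_v$-length at least $1$. Hence \eqref{coarea} gives $1\leq\langle\vr_v,\vr_u\rangle_Q\leq\|\vr_u\|_Q\|\vr_v\|_Q$. Letting $\eps\to0$ and using Proposition \ref{prop:upper}, we obtain (ii).

\subsection{Condition (iii) implies (iv)}
Suppose that $u$ violates \eqref{AC} on a set of parallel lines of positive outer measure. We may assume that these are horizontal, and we write $L_t=\{\im z=t\}$. For a segment $J\subset L_t$, put
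\[
\nu(J)\coloneqq\int_{J\cap\Omega}(1+|\nabla u|^2)\,ds+\sum_{B_e\cap J\neq\emptyset}\bigl(\diam B_e+o_u(e)\bigr).
\]
The functions $t\mapsto\nu([a,b]+it)$ are locally integrable. Choose a line $L_t$ on which \eqref{AC} fails, such that $u$ is regular along it and $t$ is a Lebesgue point of these functions for all rational $a,b$. We may also require that the singular measure on $\R$ that has mass $o_u(e)^2$ at the height of the center of each $B_e$ has derivative zero at $t$.

Let $0<\kappa<1/3$. We claim that there are rationals $a<b$, with $a+it$ and $b+it$ in $\Omega$, such that
\begin{equation}\label{steep}
\nu_0\coloneqq\nu([a,b]+it)<\kappa c,\qquad\text{where }c\coloneqq|u(b+it)-u(a+it)|.
\end{equation}
Otherwise, by continuity, the increment of $u$ is at most $\nu/\kappa$ on every segment of $L_t$ with endpoints in $\Omega$. From any such segment we can remove finitely many intervals in $\Omega$, and finitely many intervals with endpoints in $\Omega$ that closely enclose chords $L_t\cap B_e$, so that the remaining intervals have arbitrarily small total $\nu$-measure. Adding the increments over all these intervals would give \eqref{AC}. This proves the claim.

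Let $R=[a,b]\times[t,t+\delta]$, where $\delta$ is so small that the vertical sides of $[a,b]\times[t-\delta,t+2\delta]$ lie in $\Omega$. Every neighborhood of $\pi(R)$ contains a quadrilateral $Q\supset R$ whose sides $E,F$ are the vertical sides of $R$, and whose other sides lie in $\{\im z\leq t\}$ and $\{\im z\geq t+\delta\}$. To construct the upper side, raise the top edge of $R$ slightly, and let it pass just above the finitely many disks that meet both the old and the new edge. Every component that this curve meets then lies in $\{\im z>t+\delta\}$, and by (T3) we can go around these components along boundaries of small cells. The lower side is constructed in the same way.

Apply \eqref{upper} to the function $\im z$, truncated to $[t,t+\delta]$. Its oscillation at an end $e$ is the length of the set of $s\in[t,t+\delta]$ with $L_s\cap B_e\neq\emptyset$, and this is at most $\diam B_e$. Therefore, as $\delta\to0$,
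\[
m'(Q)\leq\frac1{\delta^2}\int_t^{t+\delta}\nu([a,b]+is)\,ds=\frac{\nu_0+o(1)}\delta .
\]

To estimate $m(Q)$, consider first the components of diameter at least $\delta$ that meet $R$. Each of them meets $[a,b]+is$ for a set of $s\in[t-\delta,t+2\delta]$ of measure at least $\delta$. So the corresponding intervals $I_u(e)$ have total length at most $3\nu_0+o(1)$. Let $T\colon\R\to\R$ have slope $0$ on these intervals and slope $1$ elsewhere. The values of $T\circ u$ on $E$ and on $F$ are then separated by at least $c-3\nu_0-o(1)$, and $T\circ u$ has zero oscillation at these components. The other components that meet $R$ satisfy $\sum o_u(e)^2=o(\delta)$, by the choice of $t$. If $Q$ is close enough to $\pi(R)$, then \eqref{upper} gives
\[
m(Q)\leq\frac{\delta(\nu_0+o(1))}{(c-3\nu_0-o(1))^2}.
\]
By \eqref{steep}, we conclude that $\inf_Qm(Q)m'(Q)\leq\kappa^2/(1-3\kappa)^2$. Since $\kappa$ is arbitrary, (iii) fails. This completes the proof of Theorem \ref{main}. \qed

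\begin{proof}[Proof of Corollary \ref{cor:unique}]
The inequality is Proposition \ref{prop:upper}. Theorem \ref{thm:round}, with $v_0=0$, gives a normalized map onto a circle domain. This map preserves $m$ and $m'$, so Theorem \ref{main} applies.
\end{proof}

\section{Further remarks on the rigidity conjecture}\label{sec9}

By Lemmas \ref{lem:cover} and \ref{lem:null} and by \eqref{three}, condition (iv) can be restated as follows. A circle domain is rigid if and only if, for each $u\in\T(\Omega)$ and each direction,
\begin{equation}\label{N}
|u(\pi(L)\cap K_u)|=0\qquad\text{for almost every line $L$ in that direction.}
\end{equation}
For example, if $\partial\Omega$ has $\sigma$-finite length, then almost every line meets only countably many components, and we recover the theorem of \cite{HS2}. Condition \eqref{N} also shows that rigidity is local. For a cell $U$, let $\Omega_U\coloneqq\Omega\cup(\Chat\setminus U)$ be the circle domain obtained by keeping only the complementary components inside $U$.

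\begin{corollary}\label{cor:local}
If a circle domain $\Omega$ is rigid, then so is $\Omega_U$ for every cell $U$. Conversely, $\Omega$ is rigid if all but countably many of its complementary components lie in cells $U$ for which $\Omega_U$ is rigid.
\end{corollary}

\begin{proof}
Multiplication by a smooth cut-off, supported in $U$ and equal to $1$ near $K\cap U$, maps $\T(\Omega)$ into $\T(\Omega_U)$ and vice versa. Hence $\Omega_U$ is rigid if and only if \eqref{N} holds in $\Omega$ with $K_u\cap U$ in place of $K_u$. Both assertions follow, since any union of cells is a countable union of some of them.
\end{proof}

In Rajala's example, the disks are extremely close to the point components, relative to their size. The next result shows that this feature cannot be avoided.

\begin{corollary}\label{cor:sep}
Let $\Omega$ be a circle domain with $\infty\in\Omega$, and let $P$ be the set of its point components. Suppose that there is $\kappa>0$ such that $\dist(B,P)\geq\kappa\diam B$ for every complementary disk $B$. If $\Omega$ is rigid, then every compact subset of $P$ is conformally removable.
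\end{corollary}

\begin{proof}
Let $h$ be a homeomorphism of $\Chat$ that fixes $\infty$ and is conformal off a compact set $A\subset P$. By Koebe's distortion theorem, $(\diam h(B))^2$ is at most a constant times the area of $h(B)$, for every complementary disk $B$. So the real and imaginary parts of $h$, cut off near $\infty$, belong to $\T(\Omega)$. By \eqref{N}, on almost every horizontal or vertical line they map the points of $A$ to a null set. They are smooth off $A$, with derivatives that are square integrable near $A$. Hence they are absolutely continuous on almost every such line, with derivative zero almost everywhere on $A$. It follows that $h\in W^{1,2}_{\rm loc}(\C)$ and $\partial_{\bar z}h=0$ almost everywhere, so $h$ is a M\"obius transformation.
\end{proof}

The converse is \cite[Theorem 1.10]{N2}, which relies on \cite{OA2}. Together, the two results show that for these domains rigidity is equivalent to the removability of all compact sets of point components.

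We end with a question that our method leaves open. The map of Theorem \ref{thm:round} may turn points into disks, or disks into points. We do not know whether every non-rigid circle domain admits a non-M\"obius conformal map onto a circle domain that extends to a homeomorphism of the sphere.

\end{document}
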